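\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The Dirichlet isospectral problem for stadia}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Bunimovich stadium is determined by its Dirichlet spectrum among all bounded convex plane domains, with no assumption of regularity, symmetry or closeness. The main step is a Poisson relation for the wave trace that holds in every bounded convex plane domain.
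\end{abstract}

\maketitle

\section{Introduction}

In 1966 Kac \cite{kac} asked whether a plane domain can be recognized from the frequencies at which it vibrates. For a bounded domain $\Omega\subset\R^2$, let $\Delta=\Delta_\Omega$ be the operator $-\pa_1^2-\pa_2^2$ with the Dirichlet boundary condition, and let $0<\lambda_1<\lambda_2\le\cdots$ be its eigenvalues. Gordon, Webb and Wolpert \cite{gww} found non-congruent domains with the same eigenvalues. Their domains are not convex, and for convex plane domains Kac's question is still open.

One may then ask which individual shapes can be heard within a large class. Disks can, by the isoperimetric inequality. So can certain nearly circular ovals, by Watanabe \cite{wat}, and ellipses of small eccentricity, by Hezari and Zelditch \cite{hz}; in these results the competing domains are smooth. Koval \cite{kov} proved local spectral uniqueness for almost every ellipse, and Zhou \cite{zhou} recently showed that analyticity can be heard among smooth strictly convex domains. For shapes with a singular boundary, the known results usually compare domains of a prescribed form. Thus Durso \cite{durso} determined triangles among triangles, and Hezari, Lu and Rowlett \cite{hlr} determined non-obtuse trapezoids among such trapezoids.

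This paper concerns the standard example of a chaotic drum. A \emph{stadium} is the set of points at distance less than $R>0$ from a segment of length $a>0$. Its billiard flow is ergodic \cite{bun}, and its boundary is $C^{1,1}$ but not $C^2$. The closest earlier result is due to Chen, Kaloshin and Zhang \cite{ckz}, who proved rigidity of piecewise analytic Bunimovich tables under certain deformations that preserve the length spectrum. To our knowledge it has remained open whether any stadium is determined by its eigenvalues, even among nearby convex domains. We settle the question in the whole convex class.

\begin{theorem}\label{th:main}
Let $S$ be a stadium, and let $\Omega\subset\R^2$ be a bounded convex domain with the same Dirichlet spectrum. Then $\Omega$ is congruent to $S$. It is enough to assume that $\lambda_j(\Omega)-\lambda_j(S)=o(j^{1/4})$ as $j\to\infty$.
\end{theorem}

The strategy comes from \cite{hlr}. There the heat invariants of a trapezoid are supplemented by its height. The height is recognized because the orbits bouncing between the parallel sides produce a wave trace singularity of order $\frac12$, which isolated diffractive orbits cannot imitate. A stadium has the same family of orbits. The new difficulty is that the competing domain may have, for example, a dense set of corners. The Poisson relation is known for smooth domains \cite{am,gm,ps} and for polygons and conic manifolds \cite{durso,hil,wu}, but these results cover neither such a domain nor the stadium itself.

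For $\psi\in C_c^\infty(0,\infty)$ and $T>0$, we measure the singularity of the wave trace at time $T$ by
\[
I_\Omega(T,k)=\sum_{j\ge1}\psi\big(\sqrt{\lambda_j}/k\big)\,e^{-iT\sqrt{\lambda_j}},\qquad k\to\infty .
\]
The trivial bound is $O(k^2)$, and a singularity of order $\frac12$ in the sense of \cite{hlr} has size $k^{3/2}$. Our second theorem says that in a convex domain, every singularity of positive order comes from a closed geodesic (Definition \ref{d:geod}).

\begin{theorem}\label{th:poisson}
Let $\Omega\subset\R^2$ be a bounded convex domain with inradius $r$, and let $T>0$. Suppose that $I_\Omega(T,k)\ne O(k^{1+\eps})$ for some $\psi$ and some $\eps>0$. Then $T$ is the length of a closed geodesic in $\Omega$, and $T\ge4r$.
\end{theorem}

The proof uses several known devices. We smooth the boundary at a scale depending on the frequency, in the spirit of Ivrii \cite{iv}. We then use a dilation multiplier, which goes back to Morawetz \cite{mor}, in a propagation estimate of the kind developed in \cite{hss}; the hyperbolic tangent of a dilation generator was used for such estimates by Soffer \cite{sof}. The inequality $T\ge 4r$ for periodic billiard orbits is due to Ghomi \cite{gho}.

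\subsection{Organization of the paper}
Section \ref{s:heat} recalls the heat invariants and uses the heat trace to control the effect of smoothing a convex domain. Theorem \ref{th:poisson} is proved in Section \ref{s:wave}. In Section \ref{s:stadium} we compute the singularity created by the bouncing ball orbits of a stadium. Section \ref{s:proof} deduces Theorem \ref{th:main}.

\section{Heat trace invariants of convex domains}\label{s:heat}

A bounded convex domain is Lipschitz, so the following result shows that its area $A$ and perimeter $L$ can be heard.

\begin{prop}[Brown \cite{brown}]\label{p:heat}
For a bounded Lipschitz domain $\Omega\subset\R^2$,
\[
\Tr e^{-t\Delta_\Omega}=\frac{A}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+o(t^{-1/2}),\qquad t\downarrow0 .
\]
\end{prop}

The heat trace also bounds the change in the wave trace when the domain changes.

\begin{prop}\label{p:compare}
If $\Omega_1,\Omega_2$ are bounded convex domains that intersect, and $k\ge1$, then
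\[
|I_{\Omega_1}(T,k)-I_{\Omega_2}(T,k)|\le C_{\psi,T}\,k^3\,|\Omega_1\triangle\Omega_2| .
\]
\end{prop}

\begin{proof}
Comparing both domains with their intersection, we may assume $\Omega_1\subset\Omega_2$. For a compact set $\Gamma$ put $X_i=\{x:x+\Gamma\subset\Omega_i\}$. We claim that $|X_2\setminus X_1|\le|\Omega_2\setminus\Omega_1|$. If $\Omega_1=\Omega_2\cap\{z\cdot\nu<s\}$, choose $z_0\in\Gamma$ maximizing $z\cdot\nu$; then $(X_2\setminus X_1)+z_0\subset\Omega_2\setminus\Omega_1$. The general case follows by making countably many such cuts, since boundaries of convex sets have measure zero.

By the Feynman--Kac formula, $\Tr e^{-t\Delta_{\Omega_i}}$ is $(4\pi t)^{-1}$ times the expectation of $|X_i|$ when $\Gamma$ is a Brownian loop. Let $N_i(s)$ count the $j$ with $\sqrt{\lambda_j(\Omega_i)}\le s$. Then
\[
\int_0^\infty 2ts\,e^{-ts^2}(N_2-N_1)(s)\,ds\le\frac{|\Omega_2\setminus\Omega_1|}{4\pi t}.
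\]
Domain monotonicity gives $N_2\ge N_1$. Taking $t=k^{-2}$, we see that the integral of $N_2-N_1$ over the support of $\psi(\cdot/k)$ is at most $Ck^3|\Omega_2\setminus\Omega_1|$. Since $\psi(s/k)e^{-iTs}$ has a bounded derivative, an integration by parts finishes the proof.
\end{proof}

\begin{defn}
A family of smooth convex domains $D=D_\delta$ is \emph{$\delta$-regular} if $B(0,C^{-1})\subset D\subset B(0,C)$ and the curvature, as a function of arclength, satisfies
\[
0\le\kappa\le C\delta^{-1},\qquad|\pa_s^j\kappa|\le C_j\delta^{-j}(1+\kappa),
\]
with constants independent of $\delta$.
\end{defn}

\begin{lemma}\label{l:smooth}
For every bounded convex domain $\Omega\ni0$ there is a $\delta$-regular family with $|D\triangle\Omega|=O(\delta^2)$ that converges to $\Omega$ in the Hausdorff metric.
\end{lemma}

\begin{proof}
Write $\pa\Omega$ in polar coordinates as $|z|=1/g(\phi)$. Then $g$ is positive and Lipschitz, and $\mu=g''+g$ is a finite nonnegative measure. Convolve $g$ and $\mu$ with the even probability density $(\pi\delta)^{-1}\sech(\phi/\delta)$. The resulting functions satisfy
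\[
\|g_\delta-g\|_{L^1}\le C\delta^2,\qquad 0<\mu_\delta\le C\delta^{-1},\qquad |\mu_\delta^{(j)}|\le C_j\delta^{-j}\mu_\delta,\qquad|g_\delta^{(j+1)}|\le C_j\delta^{-j},
\]
and $g_\delta\to g$ uniformly. The curve $|z|=1/g_\delta$ has curvature $\mu_\delta g_\delta^3(g_\delta^2+g_\delta'^2)^{-3/2}$ and line element $g_\delta^{-2}(g_\delta^2+g_\delta'^2)^{1/2}d\phi$. The required bounds follow.
\end{proof}

\section{Poisson relation and singularities of the wave trace for convex domains}\label{s:wave}

We write $H_\Omega(\xi)=\sup_{z\in\Omega}z\cdot\xi$ for the support function of $\Omega$.

\begin{defn}\label{d:geod}
A \emph{closed geodesic} of length $T$ in a convex domain $\Omega$ is a $T$-periodic Lipschitz path $x:\R\to\overline\Omega$ such that $|\dot x|=1$ almost everywhere and $\ddot x=-\nu\mu$. Here $\mu$ is a locally finite nonnegative measure, and for $\mu$-almost every $t$, $\nu(t)$ is a unit vector with $x(t)\cdot\nu(t)=H_\Omega(\nu(t))$.
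\end{defn}

Thus the path is pushed only at the boundary, and only perpendicularly to a support line. This includes ordinary billiard orbits, gliding orbits, and the generalized billiard trajectories of \cite{bb}.

Throughout this section $h=1/k$ is small, $\delta$ and $\sigma$ are fixed positive powers of $h$ with
\begin{equation}\label{scales}
\delta\le h/\delta\le\sigma^9,
\end{equation}
$D$ is $\delta$-regular, and $\Delta=\Delta_D$. All constants are independent of $h$.

\subsection{Propagation of wave packets}
Let $D'=\{x\in D:\dist(x,\pa D)>2\delta\}$. A \emph{packet} at $(x,p)\in D'\times\R^2$ is a function
\begin{equation}\label{packet}
u(z)=\delta^{-1}\varphi\big((z-x)/\delta\big)\,e^{ip\cdot z/h},
\end{equation}
where $\varphi$ is smooth, is supported in the unit disk, and has all derivatives bounded independently of $h$.

Suppose that $X$ is self-adjoint, $X_0\in\R$, and $(\delta/h)(X-X_0)$ maps packets at $(x,p)$ to packets at $(x,p)$. Then $\|(X-X_0)^ju\|=O(\sigma^{9j})$ for every $j$. Hence the spectral projection of $u$ onto $|X-X_0|>\sigma/2$ is $O(h^\infty)$, and we say that $u$ is \emph{concentrated at} $X=X_0$. For example, if $p$ is bounded then $u$ is concentrated at $h^2\Delta=|p|^2$.

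\begin{prop}\label{p:step}
Fix $\tau>0$, $f\in C_c^\infty(0,\infty)$ and a compact set $\mathbb A\subset\R^2\setminus\{0\}$. There is a constant $C$ with the following property. Let $u,u'$ be packets at $(x,p),(x',p')\in D'\times\mathbb A$, and put $\hat p=p/|p|$, $\hat p'=p'/|p'|$ and $q=(x'-x)/\tau$. Then $\langle f(h\sqrt\Delta)e^{-i\tau\sqrt\Delta}u,u'\rangle=O(h^\infty)$ uniformly, unless
\begin{equation}\label{step}
H_D(\hat p-q)+H_D(q-\hat p')\le\tau+x\cdot\hat p-x'\cdot\hat p'+C\sigma .
\end{equation}
\end{prop}

The classical reason is as follows. Let $c(t)$ move inside $D$ with constant velocity $v$. Along a billiard trajectory $(z,\xi)$ of unit speed, the quantity $(z-c(t))\cdot\xi+v\cdot z-t$ is constant in free flight and decreases at each reflection. We quantize this quantity after making the vector field $z-c(t)$ tangent to the boundary.

Let $\gamma(s)$ parametrize $\pa D$ by arclength, with outer normal $\nu(s)$. Put
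\[
\ell=\sigma^3\delta,\qquad\rho=\sigma^4\delta,\qquad\hbar=h/\rho\le\sigma^5 .
\]
By Blaschke's rolling theorem, $z=\gamma(s)-y\nu(s)$ defines coordinates on the layer $0\le y<\ell$, with Jacobian $J=1-\kappa y=1+O(\sigma^3)$. Assume that $v$ is bounded and that
\[
m(t,s):=(\gamma(s)-c(t))\cdot\nu(s)\ge\sigma
\]
on the time interval considered. Fix an integer $M$ with $\sigma^M\le h^2$. Fix a smooth function $\chi$ on $[0,\infty)$ equal to $1$ on $[0,\frac12]$ and supported in $[0,\frac34]$. Set
\[
\vartheta=(1+y/\rho)^{-M},\qquad\theta=\vartheta\,\chi(y/\ell),\qquad\Theta=m\theta\nu,\qquad W=z-c(t)-\Theta .
\]
For a real constant $b$, define
\[
K=K(t)=\frac hi\Big(W\cdot\nabla+\frac12\dv W\Big)+v\cdot z-(1+2\sigma)t-b .
\]
Since $W$ is tangent to $\pa D$, the operator $K$ is essentially self-adjoint on $C^\infty(\overline D)$. Both $K$ and its unitary group preserve the space of smooth functions vanishing on $\pa D$. Commutators are understood as forms on this space, and $\ad Y=[K,Y]$. Finally, put
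\[
P=h^2\Delta-1,\qquad\|u\|_1^2=\|u\|^2+\|h\nabla u\|^2,\qquad\dot K=\pa_tK+\frac{i}{2h}[P,K].
\]

\begin{lemma}\label{l:comm}
There are $c_0>0$ and a quadratic form $N$, with $\sigma\|u\|_1^2\le N(u)\le Ch^{-1}\|u\|_1^2$, such that
\begin{equation}\label{sign}
\dot K\le(1+\sigma)P-c_0N,
\end{equation}
and for every $j\ge0$,
\begin{equation}\label{ad}
|(\ad^jP)(u)|\le C_j\hbar^j\|u\|_1^2,\qquad|(\ad^j\dot K)(u)|\le C_j\sigma^{-4}\hbar^jN(u).
\end{equation}
\end{lemma}

\begin{proof}
Integration by parts gives $\dot K=P-2\sigma-Q=(1+\sigma)P-\sigma\|\cdot\|_1^2-Q$, where
\[
Q(u)=\int_D\Big(h^2\re\sum_{i,j}\pa_i\Theta_j\,\pa_iu\,\pa_j\bar u-\frac{h^2}4(\nabla^2\dv\Theta)|u|^2+h\im(\bar u\,\pa_t\Theta\cdot\nabla u)\Big)
\]
and $\nabla^2=\pa_1^2+\pa_2^2$. There are no boundary terms, because $W\cdot\nu$ and $u$ vanish on $\pa D$. If $\xi$ has normal and tangential components $\xi_\nu$ and $\xi_e$, then
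\[
\sum_{i,j}\pa_i\Theta_j\,\xi_i\xi_j=-m\theta'\xi_\nu^2+J^{-1}\theta\,(m\kappa\,\xi_e^2+\pa_sm\,\xi_e\xi_\nu),\qquad
\dv\Theta=-m\theta'+J^{-1}\theta m\kappa .
\]
Here $\pa_sm=\kappa\,(\gamma-c)\cdot\gamma'$. Put $\omega=-m\vartheta'=Mm\vartheta/(\rho+y)$ and
\[
N(u)=\sigma\|u\|_1^2+\int_{y<\ell}\Big(\omega|h\pa_yu|^2+\frac{h^2\omega}{(\rho+y)^2}|u|^2+m\kappa\vartheta|h\pa_su|^2\Big).
\]

We first prove \eqref{sign}. Since $\vartheta=O(h^2)$ for $y\ge\ell/2$, replacing $\theta$ by $\vartheta$ on the layer changes $Q(u)$ by $O(h)\|u\|_1^2$. On the layer we have $\rho+y\le2\sigma^3\delta$, $m\ge\sigma$ and $|\pa_s^jm|\le C_j\delta^{-j}$. Therefore
\begin{align*}
\vartheta\,|\pa_sm\,\xi_e\xi_\nu|&\le\tfrac12m\kappa\vartheta\,\xi_e^2+C\sigma\omega\,\xi_\nu^2,\\
\vartheta\,|\pa_tm|\,|h\pa_yu|\,|u|&\le\sigma\omega|h\pa_yu|^2+C\sigma\delta|u|^2,\\
\nabla^2(\omega+J^{-1}\vartheta m\kappa)&=\big((M+1)(M+2)+O(\sigma)\big)\,\omega\,(\rho+y)^{-2}.
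\end{align*}
As $u=0$ at $y=0$, Hardy's inequality gives
\[
\int_0^\ell\omega|\pa_yu|^2\,dy\ge\frac{(M+2)^2}4\int_0^\ell\frac{\omega|u|^2}{(\rho+y)^2}\,dy .
\]
(Integrate $(\rho+y)^{-M-3}|u|^2$ by parts, drop the negative term at $y=\ell$, and apply Cauchy--Schwarz.) Since $(M+2)^2>(M+1)(M+2)$, we obtain $Q+\sigma\|\cdot\|_1^2\ge c_0N$ for small $h$. This is \eqref{sign}.

We turn to \eqref{ad}. For a positive weight $w$, let $\mathcal S(w)$ be the class of functions $f$ with $|\pa^\alpha f|\le C_\alpha\rho^{-|\alpha|}w$ for all $\alpha$. We have $K=-ihW\cdot\nabla+k_0$, where the components of $W$ lie in $\mathcal S(1)$ and $\nabla k_0\in\mathcal S(1+h\rho^{-2})$. For first order differential operators $Z,Z'$, the symmetry of $K$ on $C^\infty(\overline D)$ shows that $\ad$ sends the form $\langle Zu,Z'u\rangle$ to
\begin{equation}\label{leibniz}
\langle[K,Z]u,Z'u\rangle-\langle Zu,[K,Z']u\rangle .
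\end{equation}
The operators $f_0+f\cdot h\nabla$ with coefficients in $\mathcal S(1)$ are preserved by $\hbar^{-1}[K,\cdot\,]$. This proves the first bound in \eqref{ad}.

For the second bound, it remains to treat $Q$. On the layer, in the coordinates $(s,y)$, put
\[
w_1=(\vartheta/\rho)^{1/2},\qquad w_2=(\vartheta(1+\kappa))^{1/2},\qquad w_0=1+\hbar w_1 .
\]
By $\delta$-regularity, $w_i^{\pm1}\in\mathcal S(w_i^{\pm1})$. Let $\mathcal M$ consist of the operators $f_0+f_1h\pa_y+f_2h\pa_s$, where $f_i\in\mathcal S(w_i)$ is supported in $y<\ell$. The formulas above express $Q$ as a finite sum of forms $\langle Zu,Z'u\rangle$ with $Z,Z'\in\mathcal M$. The coefficient of $\pa_s$ in $W$ is $J^{-1}(\gamma-c)\cdot\gamma'$, whose $y$-derivative lies in $\mathcal S(1+\kappa)$. Together with
\[
\rho(1+\kappa)w_1\le Cw_2\le C'w_1,\qquad(\rho+\hbar)w_1\le Cw_0,
\]
this gives $[K,\mathcal M]\subset\hbar\mathcal M$. Finally, $m\ge\sigma$ and $1+y/\rho\le2/\sigma$ imply $\|Zu\|^2\le C\sigma^{-4}N(u)$ for $Z\in\mathcal M$. The second bound now follows from \eqref{leibniz}.
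\end{proof}

\begin{lemma}\label{l:weight}
Let $B=\sigma^{-2}K$, $F=1+\tanh B$ and $g=\sech B$. If $u=e^{-itP/2h}u_0$ with $u_0\in C_c^\infty(D)$, then
\[
\sigma^2\frac d{dt}\langle Fu,u\rangle\le2\|gPu\|\,\|gu\|-\frac{c_0}2\sigma\|gu\|^2+O(h^\infty)\|u\|_1^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{ad} and Gronwall's inequality, $\|e^{isB}u\|_1\le e^{|s|}\|u\|_1$. Let $\mathcal A$ be the algebra of functions
\[
\Phi(\alpha,\beta)=\int e^{i(s\alpha+s'\beta)}\,d\mu(s,s'),\qquad\int e^{|s|+|s'|}\,d|\mu|<\infty .
\]
For a bounded form $Y$ on $H^1_0(D)$, the form $\Phi[Y]=\int e^{isB}Ye^{is'B}\,d\mu$ is again bounded. Write $\zeta=\alpha-\beta$. If $\Phi$ and $\zeta^j\Phi$ lie in $\mathcal A$, and $Y$ is $P$ or $\dot K$, then integration by parts gives $(\zeta^j\Phi)[Y]=\sigma^{-2j}\Phi[\ad^jY]$.

Put $G=\sech\alpha\,\sech\beta$ and consider the following two elements of $\mathcal A$:
\[
\Phi_1=\frac{\tanh\alpha-\tanh\beta}{\alpha-\beta}=G\,\frac{\sinh\zeta}{\zeta},\qquad
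\Phi_2=\frac{\sech^2\alpha+\sech^2\beta}2=G\cosh\zeta-\frac12G^2\sinh^2\zeta .
\]
Duhamel's formula for $e^{isB}$ gives $\sigma^2\frac d{dt}\langle Fu,u\rangle=\Phi_1[\dot K](u)$. Also, $\Phi_2[P](u)=\re\langle gPu,gu\rangle$.

Taylor's formula in $\zeta$, with integral remainder, gives for every $n\geq 1$
\[
\Phi_1=G+\sum_{0<j<n}a_j\zeta^{2j}G+\zeta^{2n}R_1,\qquad
\Phi_2=G+\sum_{0<j<n}\zeta^{2j}(a_j'G+a_j''G^2)+\zeta^{2n}R_2 .
\]
The remainders $R_1,R_2$ are integrals over $|\lambda|<1$ of $Ge^{\lambda\zeta}$ and its square, against bounded densities. The Fourier transform of $e^{\lambda\alpha}\sech\alpha$ is $\pi\sech(\frac\pi2(s+i\lambda))$, whose norm in $L^1(e^{|s|}ds)$ is $O(\log\frac2{1-|\lambda|})$. Hence $R_1,R_2\in\mathcal A$.

Now use \eqref{ad}, the inequality $\sigma^{-2}\hbar\le\sigma^3$, and the boundedness of $g$ in $\|\cdot\|_1$. As $n$ is arbitrary, we get
\begin{align*}
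\sigma^2\tfrac d{dt}\langle Fu,u\rangle&=\dot K(gu)+O(\sigma^2)N(gu)+O(h^\infty)\|u\|_1^2,\\
\re\langle gPu,gu\rangle&=P(gu)+O(\sigma^6)\|gu\|_1^2+O(h^\infty)\|u\|_1^2 .
\end{align*}
The lemma follows from these identities and \eqref{sign}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step}]
Replacing $h$ by $h/|p|$ affects only constants, so we assume $|p|=1$. By concentration in energy we may also assume $|p'|=1+O(\sigma)$.

We first prove the statement for the operator $e^{-i\tau P/2h}$. Take $c,c'\in(1-C_1\sigma)\overline D$, and let $v=(c'-c)/\tau$ and $c(t)=c+tv$. If the constant $C_1$ is large, then $m\ge\sigma$ for $0\le t\le\tau$. Choose $b=(x-c)\cdot p+v\cdot x+\sigma$. Packets are supported outside the layer, where $W=z-c(t)$. So packets at $(x,p)$ are concentrated at $K(0)=-\sigma$, and $u'$ is concentrated at $K(\tau)=K'$, where
\[
K'=c\cdot(p-q)+c'\cdot(q-p')-x\cdot p+x'\cdot p'-(1+2\sigma)\tau-\sigma .
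\]
If \eqref{step} fails with a large enough $C$, then we can choose $c,c'$ so that $K'\ge\sigma$.

Let $u_j(t)=\sigma^{-2j}P^je^{-itP/2h}u$, so that $Pu_j=\sigma^2u_{j+1}$ and $\|u_j\|_1=O(\sigma^{7j})$. Put $E(t)=\sum_{j<n}\langle Fu_j,u_j\rangle$. Each $u_j(0)$ is a packet at $(x,p)$, and $F=O(e^{-1/\sigma})$ where $K\le-\sigma/2$. Thus $E(0)=O(h^\infty)$. By Lemma \ref{l:weight},
\[
\sigma^2E'\le\sum_{j<n}\Big(2\sigma^2\|gu_{j+1}\|\,\|gu_j\|-\frac{c_0}2\sigma\|gu_j\|^2\Big)+O(h^\infty)\le\sigma^2\|u_n\|^2+O(h^\infty).
\]
Since $F\ge0$ and $n$ is arbitrary, $\langle Fu_0,u_0\rangle=O(h^\infty)$ at $t=\tau$. As $F\ge1$ where $K\ge0$, it follows that $\langle e^{-i\tau P/2h}u,u'\rangle=O(h^\infty)$.

To pass to the wave group, use that $u$ is concentrated at $P=0$, and write
\[
\chi(|P|/\sigma)\,f(\sqrt{1+P})\,e^{-i\tau\sqrt{1+P}/h}=\int a_h(t)\,e^{-itP/2h}\,dt
\]
by Fourier inversion. The function $a_h$ is polynomially bounded in $1/h$. By non-stationary phase, its $L^1$ norm outside an interval $|t-\tau|\le C_2\sigma$ is $O(h^\infty)$. Changing $\tau$ by $O(\sigma)$ changes both sides of \eqref{step} by $O(\sigma)$. So the first part of the proof applies throughout that interval, once $C$ is increased.
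\end{proof}

\subsection{Localization of the wave trace}

\begin{defn}
Fix $T>0$ and an integer $n\ge2$, and let $\tau=T/n$. An \emph{$n$-chain in $D$ with defect $\eta$} is a cyclic sequence $(x_i,p_i)_{i\in\Z/n\Z}$ of points $x_i\in\overline D$ and unit vectors $p_i$ such that, with $q_i=(x_{i+1}-x_i)/\tau$,
\begin{equation}\label{chain}
\sum_i\big(H_D(p_i-q_i)+H_D(q_i-p_{i+1})\big)\le T+\eta .
\end{equation}
We denote by $V$ the length of the closed polygon with vertices $p_0,q_0,p_1,q_1,\dots$
\end{defn}

A closed polygon of length $V$ lies in a disk of radius $V/4$, centered midway between two points that bisect its length. If $w$ is the center, then $\sum|q_i|^2\le\sum|q_i-w|^2$, because $\sum q_i=0$. Also $\sum|p_i-q_i|\le V$. Hence
\begin{equation}\label{V}
\frac V4\ge\Big(\frac1n\sum|q_i|^2\Big)^{1/2}\ge1-\frac Vn,\qquad\text{and so}\qquad V\ge\frac{4n}{n+4}.
\end{equation}

Fix $\varphi$ in \eqref{packet} with $\|\varphi\|=1$, and denote the resulting packets by $u_{x,p}$. Put
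\[
\mathcal E_D(x,p)=\langle\psi(h\sqrt\Delta)e^{-iT\sqrt\Delta}u_{x,p},u_{x,p}\rangle .
\]

\begin{prop}\label{p:local}
Given $\psi$, $T$ and $n$, there are a compact annulus $\mathbb A\subset\R^2\setminus\{0\}$ and a constant $C$ with the following property. Suppose that a measurable set $\mathcal G\subset D'\times\mathbb A$ contains every $(x,p)\in D'\times\mathbb A$ for which $(x,\hat p)$ belongs to an $n$-chain with defect $C\sigma$. Then
\[
I_D(T,1/h)=(2\pi h)^{-2}\int_{\mathcal G}\mathcal E_D(x,p)\,dx\,dp+O(h^{-2}\delta).
\]
\end{prop}

\begin{proof}
For $X\subset D'\times\R^2$ let $\Pi_X=(2\pi h)^{-2}\int_X\langle\,\cdot\,,u_{x,p}\rangle u_{x,p}\,dx\,dp$. By Plancherel's theorem, $0\le\Pi_X\le1$, and $\Pi_{D'\times\R^2}$ is multiplication by a function that equals $1$ at distance more than $3\delta$ from $\pa D$.

Choose $f\in C_c^\infty((0,\infty);[0,1])$ equal to $1$ on the support of $\psi$, and abbreviate $f(h\sqrt\Delta)$ and $\psi(h\sqrt\Delta)$ to $f$ and $\psi$. The Dirichlet heat kernel is dominated by the free one, so the kernel of $f^2$ is $O(h^{-2})$ on the diagonal. Choose $\mathbb A$ to contain a neighborhood of $\{p:|p|\in\operatorname{supp}f\}$. For $p\notin\mathbb A$, applying powers of $h^2\Delta-|p|^2$ shows that $\|fu_{x,p}\|=O(h^j(1+|p|)^{-j})$ for every $j$. Hence, with $\Pi=\Pi_{D'\times\mathbb A}$, the nonnegative operator $f(1-\Pi)f$ has trace $O(h^{-2}\delta)$.

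Let $U=f^2e^{-i\tau\sqrt\Delta}$, and let $X$ be the complement of $\mathcal G$ in $D'\times\mathbb A$. Inserting $\Pi$ a total of $n$ times gives
\[
I_D=\Tr(\psi U^n)=\Tr(\Pi_{\mathcal G}\psi U^n)+\Tr\big(\Pi_X\psi U(\Pi U)^{n-1}\big)+O(h^{-2}\delta).
\]
The first term on the right is the integral in the statement. The second is an integral, over cyclic sequences of $n$ packets starting in $X$, of a product of $n$ bounded matrix elements. If \eqref{step} held at every step, then summing would give \eqref{chain} with defect $O(\sigma)$, since the terms $x_i\cdot\hat p_i$ cancel. This is excluded by the choice of $X$. So one factor is $O(h^\infty)$, by Proposition \ref{p:step}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:poisson}]
We may assume $\eps\le1$ and $B(0,r)\subset\Omega$. Take $\delta=h^{1-\eps/2}$ and $\sigma=h^{\eps/18}$, and let $D$ be given by Lemma \ref{l:smooth}. Then $I_\Omega-I_D=O(k^{1+\eps})$ by Proposition \ref{p:compare}.

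Fix $n$. If $D$ had no $n$-chain with defect $C\sigma$ for all small $h$, then Proposition \ref{p:local} with $\mathcal G=\emptyset$ would give $I_\Omega=O(k^{1+\eps})$. So such chains exist along a sequence $h\to0$, and a subsequence converges to an $n$-chain in $\Omega$ with defect $0$. Since $H_\Omega(\xi)\ge r|\xi|$, this chain satisfies $rV\le T$. Letting $n\to\infty$ in \eqref{V} gives $T\ge4r$.

Let $x^{(n)}$ be the $T$-periodic piecewise linear path with $x^{(n)}(i\tau)=x_i$. Over one period its velocity has variation at most $T/r$, and $\int\big||\dot x^{(n)}|-1\big|\,dt\le\tau T/r$. By Helly's theorem, a subsequence converges to a path $x$ in $\overline\Omega$ of unit speed whose velocity has bounded variation. Write $\ddot x=-\nu\mu$ with $|\nu|=1$ and $\mu\ge0$. By \eqref{chain}, the subadditivity of $H_\Omega$ and lower semicontinuity, we have over one period
\[
\int H_\Omega(\nu)\,d\mu\le T=\int|\dot x|^2\,dt=\int x\cdot\nu\,d\mu .
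\]
As $x\cdot\nu\le H_\Omega(\nu)$, equality holds $\mu$-almost everywhere. So $x$ is a closed geodesic.
\end{proof}

\section{Closed geodesics inside a stadium and their singularity contribution}\label{s:stadium}

Let $S$ be the set of points at distance less than $1$ from $[-\frac a2,\frac a2]\times\{0\}$. Its boundary consists of two \emph{flats} and two semicircular \emph{caps}, which meet at four \emph{junctions}. The vertical orbits between the flats have length $4$. In this section
\[
T=4,\qquad\sigma=h^{1/20},\qquad\delta=h^{1/2}\sigma^{1/4},
\]
so that \eqref{scales} holds.

We smooth $S$ only near the junctions. There the boundary is the graph of a convex function $w$, where $w''=0$ on one side of the junction and $w''\ge1$ is smooth on the other. Multiply $w''$ by a cutoff at scale $\eps_0\delta$ that vanishes near the junction. Then restore the zeroth and first moments of $w''$ by adding a function of size $O(\eps_0)$, smooth at scale $\delta$ and supported on the circular side at distance between $\delta/2$ and $\delta$. For small fixed $\eps_0$ the result is nonnegative. Integrating twice, we obtain a $\delta$-regular domain $D$. Its boundary coincides with $\pa S$ outside an $O(\delta)$-neighborhood of the junctions, and lies within $O(\delta^2)$ of $\pa S$. By Proposition \ref{p:compare},
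\begin{equation}\label{SD}
I_S-I_D=O(k^3\delta^3)=o(k^{3/2}).
\end{equation}

\subsection{Chains of length four}
Superscripts $1$ and $2$ denote horizontal and vertical components.

\begin{lemma}\label{l:chains}
Fix $n$ sufficiently large in terms of $a$. For small $h$, every $n$-chain in $D$ with defect $O(\sigma)$ satisfies $p_i^1=O(\sigma)$ and $|x_i^1|\le\frac a2+\frac1{10}$.
\end{lemma}

\begin{proof}
We have $H_D(\xi)=|\xi|+\frac a2|\xi^1|+O(\delta^2|\xi|)$. Let $\mu$ be the largest of the numbers $|p_i^1|$ and $|q_i^1|$. Since $\sum q_i^1=0$, the horizontal component varies by at least $2\mu$ around the polygon $p_0,q_0,p_1,\dots$ Thus
\begin{equation}\label{Vmu}
V+a\mu\le4+O(\sigma).
\end{equation}
By \eqref{V}, $\mu\le\min(\frac a8,\frac12)$ for large $n$. The vertical components of the $p_i$ have absolute value at least $1-\mu^2\ge\frac34$. They take both signs, because $|\sum p_i|\le V\le5$. Hence $V\ge4(1-\mu^2)$, and \eqref{Vmu} gives $\frac a2\mu\le a\mu-4\mu^2\le O(\sigma)$.

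In particular the $x_i^1$ agree up to $O(\sigma)$. If $y_*$ is the greatest distance of an $x_i$ from the horizontal axis, then
\[
4(1-5/n)^2\le\tau\sum|q_i|^2=\sum x_i\cdot(q_{i-1}-q_i)\le4y_*+O(\sigma).
\]
So $y_*>0.999$ for large $n$. A point of $\overline D$ at this height has $|x^1|<\frac a2+\frac1{20}$.
\end{proof}

\subsection{Contribution of the bouncing ball family}
The following term is well known in the physics literature \cite{sscl}, and its analogue for trapezoids appears in \cite{hlr}. What requires proof is that the junctions contribute less.

\begin{prop}\label{p:bounce}
As $k\to\infty$,
\[
I_S(4,k)=\frac{a\,e^{-i\pi/4}}{\sqrt{2\pi^3}}\,k^{3/2}\int_0^\infty\psi(s)\sqrt s\,ds+o(k^{3/2}).
\]
\end{prop}

\begin{proof}
By Proposition \ref{p:local}, Lemma \ref{l:chains} and \eqref{SD},
\begin{equation}\label{IS}
I_S=(2\pi h)^{-2}\int_{\mathcal G}\mathcal E_D\,dx\,dp+o(k^{3/2}),
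\end{equation}
where $\mathcal G\subset D'\times\mathbb A$ is defined by $|p^1|\le C\sigma$ and $|x^1|\le\frac a2+\frac1{10}$. Put $\eta=h^{1/2}\sigma^{-1/2}$. This exceeds each of $\delta$, $h^{1/2}$ and $h/\delta$ by a power of $h$. Remove from $\mathcal G$ the points for which $x$ is within $\eta$ of $\pa D$, or the line $x+\R p$ passes within $\eta$ of a junction. These points have volume $O(\sigma\eta)=o(h^{1/2})$, so \eqref{IS} still holds.

For the remaining packets we use the Gaussian beam construction \cite{ral}. It states that a coherent state of width $h^{1/2}$, moving along a finite ray whose reflections are transversal and occur at smooth boundary points, stays within $h^{1/2-\eps}$ of the ray in position and momentum, up to $O(h^\infty)$. The approximate solution depends only on the boundary within that distance of the ray. Up to $O(h^\infty)$, a packet at $(x,p)$ is a superposition of coherent states centered within $o(\eta)$ of $(x,p)$. So the same statements hold for packets, with $o(\eta)$ in place of $h^{1/2-\eps}$. By Taylor's formula at $h^2\Delta=|p|^2$, the Cauchy data $\psi(h\sqrt\Delta)u_{x,p}$ and $h\sqrt\Delta\,u_{x,p}$ agree, to any finite order in $h$, with packets that do not depend on the domain.

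Let $(x,p)\in\mathcal G$, say with $p$ pointing upward. Put $t_\pm=2\mp y_0$, where $y_0$ is the vertical coordinate of $x$. Then
\[
\mathcal E_D(x,p)=\langle e^{-it_+\sqrt\Delta}\psi(h\sqrt\Delta)u_{x,p},\,e^{it_-\sqrt\Delta}u_{x,p}\rangle .
\]
The forward ray up to time $t_+$ and the backward ray up to time $t_-$ each reflect exactly once, at a distance at least $\eta$ from the junctions. The reflections are uniformly transversal, and each involves one fixed line or circle. Thus the beam estimates are uniform.

If a reflection occurs on a cap, it changes the horizontal momentum by at least a constant times $\eta$. The other reflection occurs on a flat or on the same cap, so it cannot undo this change. The two evolved packets then have separated momenta, and $\mathcal E_D=O(h^\infty)$. If both reflections occur on flats, then $\mathcal E_D=\mathcal E_Z+O(h^\infty)$, where $Z=(\R/10\Z)\times(-1,1)$ is a flat cylinder with the Dirichlet condition.

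On $Z$, the first two paragraphs of the proof of Proposition \ref{p:local} give
\[
I_Z=(2\pi h)^{-2}\int_{Z'\times\mathbb A}\mathcal E_Z\,dx\,dp+O(h^{-2}\delta).
\]
The function $\mathcal E_Z$ does not depend on $x^1$. After odd reflection, the wave group of $Z$ is a Fourier multiplier on the torus $\R^2/(10\Z\times4\Z)$. Non-stationary phase in the horizontal frequency then shows that $\mathcal E_Z=O(h^\infty)$ when $|p^1|>\eta$. Within $\{|p^1|\le\eta\}$, the set of points of $\mathcal G$ with both reflections on flats differs from $\{x\in D',\ |x^1|<\frac a2,\ p\in\mathbb A\}$ by a set of volume $O(\eta^2)=o(h^{1/2})$. Therefore
\[
I_S=\frac a{10}\,I_Z+o(k^{3/2}).
\]

Finally, Poisson summation gives
\[
\frac{I_Z}{10}=\frac1{2\pi^2}\sum_{w\in10\Z\times4\Z}\int_{\R^2}\psi(|\xi|/k)\,e^{i(w\cdot\xi-4|\xi|)}\,d\xi+O(k).
\]
The terms with $|w|\ne4$ sum to $O(k^{-\infty})$. For each of $w=(0,\pm4)$, the integral equals
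\[
2\pi\int_0^\infty\psi(s/k)J_0(4s)e^{-4is}s\,ds=\sqrt{\frac\pi2}\,e^{-i\pi/4}k^{3/2}\int_0^\infty\psi(s)\sqrt s\,ds+O(k^{1/2}),
\]
by the asymptotics of the Bessel function $J_0$. This proves the proposition.
\end{proof}

\section{Spectral uniqueness of a stadium}\label{s:proof}

One geometric fact is still needed, namely Bonnesen's inequality \cite{bon} with its equality case. We recall the proof.

\begin{prop}\label{p:bon}
A bounded convex domain $\Omega$ with area $A$, perimeter $L$ and inradius $r$ satisfies $A\le Lr-\pi r^2$. If equality holds, then $\Omega$ is a disk or a stadium of radius $r$.
\end{prop}

\begin{proof}
For $0<s\le r$ let $\Omega_s=\{x\in\Omega:\dist(x,\pa\Omega)\ge s\}$. This set is convex, and $\Omega_s+\overline{B(0,s)}\subset\overline\Omega$. Hence its perimeter is at most $L-2\pi s$. Integrating over $0<s<r$ gives the inequality.

Perimeter is strictly monotone on convex bodies. So in the case of equality, $\overline\Omega=\Omega_s+\overline{B(0,s)}$ for almost every $s$. Letting $s\to r$, we get $\overline\Omega=\Omega_r+\overline{B(0,r)}$. The convex set $\Omega_r$ has empty interior, so it is a point or a segment.
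\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:main}}]
After scaling, $S$ is the stadium of Section \ref{s:stadium}. Assume that $\lambda_j(\Omega)-\lambda_j(S)=o(j^{1/4})$. By Weyl's law, the two heat traces differ by $o(t^{-1/4})$. Proposition \ref{p:heat} then shows that $\Omega$ has area and perimeter
\[
A=\pi+2a,\qquad L=2\pi+2a .
\]

Choose a nonzero $\psi\ge0$. The sums $I_\Omega(4,k)$ and $I_S(4,k)$ have $O(k^2)$ nonzero terms, and corresponding terms differ by $o(k^{-1/2})$. So Proposition \ref{p:bounce} implies that $|I_\Omega(4,k)|\ge ck^{3/2}$ for some $c>0$ and all large $k$. By Theorem \ref{th:poisson}, the inradius of $\Omega$ satisfies $r\le1$.

Since $L>2\pi$, the function $s\mapsto Ls-\pi s^2$ is strictly increasing on $[0,1]$. Proposition \ref{p:bon} therefore gives
\[
A\le Lr-\pi r^2\le L-\pi=A .
\]
It follows that $r=1$ and that equality holds in Bonnesen's inequality. Thus $\Omega$ is the unit neighborhood of a segment, and its perimeter shows that this segment has length $a$.
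\end{proof}

\begin{remark}
Proposition \ref{p:compare} and Lemma \ref{l:comm} use both convexity and the Dirichlet condition. Our argument does not decide whether a stadium can be isospectral to a non-convex domain, or whether it is determined by its Neumann spectrum.
\end{remark}

\end{document}
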